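# Two thirds of the zeros of twisted GL(2) L-functions are simple and on the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n$ over $\mathbb Q$. We prove unconditionally that, on average over primitive Dirichlet characters $\chi$, at least $67.25\%$ of the zeros of $L(s,\pi\otimes\chi)$ are simple and on the critical line if $n=2$, and at least $27.94\%$ if $n=3$. The best previous proportions on the critical line were $36.58\%$ and $11.46\%$, the latter conditional unless $\pi$ is self-dual. The main tool is a large sieve inequality for primes with the asymptotically optimal constant.

## 1. Introduction

Fix a positive integer $q_0$. Let $\mathcal F=\mathcal F(Q)$ be the set of primitive characters of conductor $q\le Q$ with $(q,q_0)=1$. The number of primitive characters modulo $q$ is $\varphi^*(q)=\sum_{ack=q}\mu(a)\mu(c)k$, and it follows that $|\mathcal F(Q)|\sim c(q_0)Q^2$ with $c(q_0)>0$.

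Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$ whose conductor $q_\pi$ divides $q_0$. Consider the nontrivial zeros $\rho$ of $L(s,\pi\otimes\chi)$ with $|\operatorname{Im}\rho|\le T$. Summing over $\chi\in\mathcal F$, let

- $\mathcal N$ be their number, with multiplicity;
- $\mathcal N_0^s$ be the number that are simple and on the critical line;
- $\mathcal N^*$ be the number, without multiplicity, that are simple or on the critical line.

### Previous results

Conrey, Iwaniec and Soundararajan [7] combined Levinson's method with their asymptotic large sieve [6]. They put $56\%$ of the zeros on the line for $n=1$, and indicated that the method also applies to $n=2,3$. The best results I know for $n=2,3$ are those of Conrey, Kwan, Lin and Turnage-Butterbaugh [8], who take $\pi$ with trivial central character and $T=Q^\varepsilon$.

- For $n=2$, at least $1/3$ of the zeros are on the line. Conrey's refinement of Levinson's method raises this to $36.58\%$. The underlying mean value theorem requires $Q^\varepsilon\le T\le Q^{1-\varepsilon}$.
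- For $n=3$, at least $1/9$ (more precisely $0.1146\ldots$) of the zeros are on the line, provided $\pi$ is self-dual or satisfies a fourth moment hypothesis on its coefficients. The mean value theorem requires $Q^\varepsilon\le T\le Q^{1/3-\varepsilon}$.

Much more is known in degree one. Alpöge and Furman [1], with an argument found by Claude, made Montgomery's pair correlation method [13] unconditional, and Lamzouri [12] gave a second proof. They obtain $67.25\%$ for $\zeta(s)$. For Dirichlet $L$-functions, [1] reports $81.1\%$ on average over the modulus, and [9] treats prime moduli. In November 2026 Alpöge and Claude announced a formally verified proof of the Riemann hypothesis for Dirichlet $L$-functions (see [2]). This removes the hypothesis from results on simple zeros such as [5]. That theorem concerns degree one, and it is not used here.

### New results

Put
$$J(\lambda)=\frac\lambda2+\frac1{\sqrt2}\cot\frac{\lambda}{\sqrt2}.$$

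**Theorem 1.** *Let $n\in\{2,3,4\}$ and fix $\pi$ and $q_0$. Let $Q,T\to\infty$ with $\log T/\log Q\to\theta\in[0,\infty)$, and put*
$$\lambda=\frac{2+\theta}{n(1+\theta)}.$$
*Then*
$$\liminf\frac{\mathcal N_0^s}{\mathcal N}\ge 2-J(\lambda),\qquad \liminf\frac{\mathcal N^*}{\mathcal N}\ge\frac{3-J(\lambda)}2 .$$

For $\theta=0$, and in the limit $\theta\to0$, the bounds are as follows.

| $n$ | on the line, by [8] | simple and on the line | simple or on the line |
|---|---|---|---|
| 2 | 0.3658 | **0.6725** | 0.8362 |
| 3 | 0.1146 (self-dual $\pi$) | **0.2794** | 0.6397 |
| 4 | none | none | 0.4170 |

Thus most zeros of the twists of any holomorphic or Maass newform, and in particular of any elliptic curve over $\mathbb Q$, lie on the critical line. For $n=3$, no self-duality or hypothesis on the coefficients is needed.

The range of heights is also wider than before. The height $T$ may grow arbitrarily slowly. Since $J(5/9)<2$, a positive proportion of simple critical zeros persists up to $T=Q^8$ for $n=2$ and up to $T=Q^{1/2}$ for $n=3$.

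The arithmetic input is the following inequality.

**Theorem 2.** *Fix $q_0$ and $0<\varepsilon<1$. As $Q\to\infty$,*
$$\sum_{\chi\in\mathcal F(Q)}\Big|\sum_{p\in I}x_p\chi(p)\Big|^2\le(1+o(1))\,|\mathcal F(Q)|\sum_{p\in I}|x_p|^2,$$
*uniformly over all intervals $I$ of length at most $Q^{2-\varepsilon}$ and all complex numbers $x_p$ indexed by primes.*

The constant $1$ is optimal, as a single prime $p>Q$ shows. The classical large sieve has $Q^2$ in place of $|\mathcal F|$, which for $q_0=1$ loses a factor $\pi^4/18>5$. The asymptotic large sieve [6] identifies the diagonal as the main term for arbitrary coefficients of length up to $Q^{1-\varepsilon}$. For longer sums it uses special structure in the coefficients, and its application to primes in [5] uses GRH.

### The method

The guiding idea comes from Čech, Devin, Fiorilli, Matomäki and Södergren [4], who extend the unconditional support in a one-level density theorem. They use Gauss sums to turn the off-diagonal terms into an average, over primitive characters, of twisted sums over primes. They then bound this average directly by large sieve estimates, without passing to zeros of $L$-functions.

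We do the same for the off-diagonal terms of the pair correlation. Avoiding zeros is important here, because the relevant zeros would be those of the functions $L(s,\pi\otimes\chi)$ themselves. In [4] the average is a first moment, which Heath-Brown's identity splits into mean squares and fourth moments. Our average is already a mean square, so that identity is not needed. We must instead save a logarithm, and we do so by the device of Bombieri and Davenport [3].

The passage from pair correlation to critical zeros uses the rank–trace inequality of [1]. We prove the weighted form we need by the method of [12].

We write $e(x)=e^{2\pi ix}$. A star on a sum restricts it to reduced residues or to primitive characters. We use the classical large sieve [10, Chapter 7]: if $(a_m)$ is supported on $M$ consecutive integers, then both
$$\sum_{v\le V}\ \sideset{}{^*}\sum_{u\bmod v}\Big|\sum_m a_me(mu/v)\Big|^2\quad\text{and}\quad\sum_{q\le V}\ \sideset{}{^*}\sum_{\chi\bmod q}\Big|\sum_m a_m\chi(m)\Big|^2$$
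are at most $(V^2+M)\sum|a_m|^2$.

## 2. Proof of Theorem 2

Put
$$N=Q^{2-\varepsilon},\qquad K=N/Q,\qquad B=(\log Q)^4,$$
$$S(\alpha)=\sum_{p\in I}x_pe(p\alpha),\qquad \|x\|^2=\sum_{p\in I}|x_p|^2.$$
Fix $0<\delta<1/4$ and a smooth $W:\mathbb R\to[0,1]$ that is supported in $[\delta,1+\delta]$ and equals $1$ on $[2\delta,1]$. Let $w(q)=W(q/Q)\mathbf 1_{(q,q_0)=1}$ and
$$\Sigma=\sum_q w(q)\sideset{}{^*}\sum_{\chi\bmod q}\Big|\sum_{p\in I}x_p\chi(p)\Big|^2 .$$
In this section implied constants may depend on $\varepsilon$, $q_0$ and $W$.

### 2.1. An integral over the circle

For $h\in\mathbb Z$ define
$$\Delta(h)=\sum_{c\ge1}\ \sum_{d\mid h}\mu(c)\varphi(d)w(cd),$$
so that $\Delta(0)=\sum_q w(q)\varphi^*(q)$. If $(pp',q)=1$, then
$$\sideset{}{^*}\sum_{\chi\bmod q}\chi(p)\overline{\chi(p')}=\sum_{\substack{cd=q\\ d\mid p-p'}}\mu(c)\varphi(d).$$

Expand the square in $\Sigma$. The coefficient of $|x_p|^2$ is at most $\Delta(0)$. For $p\ne p'$, the coefficient of $x_p\overline{x_{p'}}$ differs from $\Delta(p-p')$ only by the terms with $(cd,pp')>1$. A divisor $d$ of $p-p'$ is coprime to $pp'$, so in these terms $p\mid c$ or $p'\mid c$. The difference is therefore at most
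$$\sum_{d\mid p-p'}\varphi(d)\frac{2Q}d\Big(\frac1p+\frac1{p'}\Big)\ll Q^{1+\varepsilon/4}\Big(\frac1p+\frac1{p'}\Big).$$
We have $\sum|x_p|/p\ll\|x\|$ and $\sum|x_p|\ll\sqrt N\|x\|$. So these differences contribute $O(Q^{2-\varepsilon/4}\|x\|^2)$ in total.

Fix a smooth, real, even $\Phi$ that is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Define the real function
$$\mathcal D(\alpha)=\sum_{h\in\mathbb Z}\Phi(h/N)\Delta(h)e(h\alpha).$$
Since $|p-p'|\le N$, we obtain
$$\Sigma\le\int_0^1|S(\alpha)|^2\mathcal D(\alpha)\,d\alpha+O(Q^{2-\varepsilon/4}\|x\|^2).\tag{1}$$

### 2.2. The size of $\mathcal D$

Define the *height* of $\alpha$ by
$$\operatorname{ht}(\alpha)=\min_{v\ge1,\ u\in\mathbb Z}\big(v+N|v\alpha-u|\big).$$
The minimum is attained with $(u,v)=1$.

**Lemma 3.**

1. *For all $\alpha$, $\mathcal D(\alpha)\ll Q^2$.*
2. *If $\operatorname{ht}(\alpha)\le K/B$, then $\mathcal D(\alpha)\ll Q^2/\log Q$.*
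3. *If $\operatorname{ht}(\alpha)>KB$, then $\mathcal D(\alpha)=\Delta(0)+O(Q^2/\log Q)$.*

*Proof.* Let $\mathcal K(\beta)=N\int\Phi(t)e(N\beta t)\,dt$. Then $\mathcal K(\beta)\ll\omega(\beta)$, where $\omega(\beta)=N(1+N|\beta|)^{-2}$. Poisson summation gives
$$\sum_{l\in\mathbb Z}\Phi(dl/N)e(dl\alpha)=\frac1d\sum_{b\in\mathbb Z}\mathcal K(\alpha-b/d).\tag{2}$$
If the points of a set $\Theta\subset\mathbb R$ are at least $\xi$ apart and at distance at least $y$ from $\alpha$, comparison with an integral gives
$$\sum_{\vartheta\in\Theta}\omega(\alpha-\vartheta)\le2\omega(y)+\frac{2}{\xi(1+Ny)}.\tag{3}$$

*Part 1.* Apply (2) and reduce each fraction $b/d$ to lowest terms. This gives
$$\mathcal D(\alpha)=\sum_{r\le2Q}A(r)\sum_{(b,r)=1}\mathcal K(\alpha-b/r),\qquad A(r)=\sum_{c,k\ge1}\mu(c)\frac{\varphi(rk)}{rk}w(crk).\tag{4}$$
We have
$$\frac{\varphi(rk)}{rk}=\frac{\varphi(r)}r\sum_{j\mid k,\ (j,r)=1}\frac{\mu(j)}j.$$
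By Möbius inversion,
$$A(r)=\frac{\varphi(r)}r\sum_{(j,r)=1}\frac{\mu(j)}jw(rj)\ll1,$$
because only $\delta Q/r\le j\le2Q/r$ contribute. The fractions in (4) are at least $1/(4Q^2)$ apart. So (3) gives $\mathcal D(\alpha)\ll N+Q^2\ll Q^2$.

*Part 2.* Let $u/v$ attain the height. Then $v\le K/B$ and $|\alpha-u/v|\le1/(BQv)$. Every other fraction in (4) is at distance at least
$$\frac1{2Qv}-\frac1{BQv}\ge\frac1{4Qv}\ge\frac B{4N}$$
from $\alpha$. Hence (3) gives $\mathcal D(\alpha)\ll N+Q^2/B$.

*Part 3.* Using $\varphi(d)=\sum_{ak=d}\mu(a)k$, write
$$\mathcal D(\alpha)-\Delta(0)=\sum_{\substack{ac\le2Q\\(ac,q_0)=1}}\mu(a)\mu(c)E(a,c),$$
where
$$E(a,c)=\sum_{k\ge1}k\,w(ack)\sum_{l\ne0}\Phi(akl/N)e(akl\alpha).$$

First suppose $ac\le(\log Q)^2$. Only $|l|\le2cK/\delta$ contribute. Remove the condition $(k,q_0)=1$ by Möbius inversion, writing $k=jk'$ with $j\mid q_0$. For fixed $j$ and $l$, the sum over $k'$ is
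$$jY\sum_{k'}F(k'/Y)e(k'ajl\alpha),\qquad Y=\frac Q{acj},\quad F(t)=tW(t)\Phi\Big(\frac{tl}{cK}\Big).$$
The function $F$ is supported in $[\delta,2]$ and satisfies $F''\ll1$. By Poisson summation, this expression is $\ll\|ajl\alpha\|^{-2}$, where $\|\cdot\|$ here denotes distance to the nearest integer.

Since $\operatorname{ht}(\alpha)>KB$, we have $\|v\alpha\|\ge B/(2Q)$ for $1\le v\le KB/2$. Also $4ajcK/\delta\le KB/2$ for large $Q$. So the points $ajl\alpha$ with $|l|\le2cK/\delta$, including $l=0$, are at least $B/(2Q)$ apart modulo $1$. It follows that $E(a,c)\ll Q^2/B^2$. These pairs $(a,c)$ contribute $O(Q^2/\log Q)$ in total.

Now suppose $ac>(\log Q)^2$. Add and subtract the term $l=0$ and use (2). With $V=2Q/c$, this gives
$$E(a,c)\ll\Big(\frac Q{ac}\Big)^2+\frac1a\sum_{\substack{d\le V\\ a\mid d}}\ \sum_{b\in\mathbb Z}\omega(\alpha-b/d).\tag{5}$$
A reduced fraction $u/v$ occurs as $b/d$ at most $V/[a,v]$ times. Group the fractions according to $Z\le[a,v]<2Z$, where $Z\le V$ is a power of $2$.

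Fractions in one group can be written with denominators that are multiples of $a$ below $2Z$. They are therefore at least $a/(4Z^2)$ apart. Each of them also satisfies
$$\omega(\alpha-u/v)\le\frac{Nv}{v+N|v\alpha-u|}\le\frac{2ZN}{KB}=\frac{2ZQ}B .$$
By (3), the group contributes $\ll(V/Z)(ZQ/B+Z^2/a)$ to the double sum in (5). Summing over $Z$ gives
$$E(a,c)\ll\frac{Q^2}{(ac)^2}+\frac{Q^2\log Q}{acB}.$$
The sum of this over $(\log Q)^2<ac\le2Q$ is $O(Q^2/\log Q)$. ∎

### 2.3. The intermediate heights

By Lemma 3, $\mathcal D$ can substantially exceed $\Delta(0)$ only on the set
$$\mathfrak S=\{\alpha\in\mathbb R/\mathbb Z:\ K/B<\operatorname{ht}(\alpha)\le KB\}.$$
We show that an exponential sum over primes cannot concentrate there, whatever its coefficients.

**Lemma 4.** $\displaystyle\int_{\mathfrak S}|S(\alpha)|^2d\alpha\ll\frac{(\log\log Q)^2}{\log Q}\|x\|^2.$

*Proof.* Let $Y_0=\sqrt N/2$, so that $Y_0/(KB)=Q^{\varepsilon/2}/(2B)$. For $Y\le Y_0$, the set $\{\operatorname{ht}\le Y\}$ is the union, over reduced fractions $u/v$, of the arcs
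$$\{u/v+\beta:\ v(1+N|\beta|)\le Y\}.$$
These arcs are disjoint, because the radii of two of them add up to at most $2Y^2/(Nvv')<1/(vv')$. Therefore
$$\mathfrak m(Y):=\int_{\operatorname{ht}(\alpha)\le Y}|S(\alpha)|^2d\alpha=\sum_v\int_{v(1+N|\beta|)\le Y}\ \sideset{}{^*}\sum_{u\bmod v}|S(u/v+\beta)|^2\,d\beta.\tag{6}$$
By the triangle inequality, we may treat the primes $p\le\sqrt N$ and $p>\sqrt N$ separately.

Suppose $x$ is supported on $p\le\sqrt N$. Then (6) and the large sieve give
$$\mathfrak m(KB)\ll\|x\|^2\int_{|\beta|\le KB/N}\Big(\sqrt N+\frac{(KB)^2}{(1+N|\beta|)^2}\Big)d\beta\ll BQ^{-\varepsilon/2}\|x\|^2,$$
which suffices.

Now suppose $x$ is supported on $p>\sqrt N$. Each such $p$ is coprime to every $v$ in (6). Put $S(\chi,\beta)=\sum_px_p\chi(p)e(p\beta)$. Expanding $e(pu/v)$ in characters gives
$$\sideset{}{^*}\sum_{u\bmod v}|S(u/v+\beta)|^2=\frac1{\varphi(v)}\sum_{\chi\bmod v}|\tau(\bar\chi)|^2|S(\chi,\beta)|^2,$$
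where $\tau$ is the Gauss sum. Let $\chi$ have conductor $f$, and write $v=fr$. Then $|\tau(\bar\chi)|^2=f$ if $r$ is squarefree and coprime to $f$, and $\tau(\bar\chi)=0$ otherwise. Hence
$$\mathfrak m(Y)=\sum_f\ \sideset{}{^*}\sum_{\chi\bmod f}\int_{\mathbb R}|S(\chi,\beta)|^2\,\sigma_f\Big(\frac Y{f(1+N|\beta|)}\Big)d\beta,\tag{7}$$
where
$$\sigma_f(R)=\frac f{\varphi(f)}\sum_{\substack{r\le R\\(r,f)=1}}\frac{\mu^2(r)}{\varphi(r)}.$$

We need three properties of $\sigma_f$.

- It vanishes for $R<1$.
- For $R\ge1$ we have $\sigma_f(R)\ge\sum_{m\le R}1/m\ge\log R$. This follows on expanding $f/\varphi(f)$ and $1/\varphi(r)$ in geometric series.
- For $f\le Q$,
$$\sigma_f(R)-\sigma_f(R/B^2)\le\frac f{\varphi(f)}\sum_{R/B^2<r\le R}\frac1{\varphi(r)}\ll(\log\log Q)^2.$$

Set
$$\mathcal U=\sum_f\ \sideset{}{^*}\sum_{\chi\bmod f}\int_{f(1+N|\beta|)\le KB}|S(\chi,\beta)|^2d\beta .$$
By (7) and the first and third properties,
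$$\int_{\mathfrak S}|S|^2=\mathfrak m(KB)-\mathfrak m(K/B)\ll(\log\log Q)^2\,\mathcal U.$$
By Parseval's identity, (7) and the second property,
$$\|x\|^2\ge\mathfrak m(Y_0)\ge\mathcal U\log\frac{Y_0}{KB}\gg\mathcal U\log Q .$$
The lemma follows. ∎

### 2.4. Conclusion

By (1) and Lemmas 3 and 4,
$$\Sigma\le(\Delta(0)+o(Q^2))\|x\|^2.$$
Moreover $\Delta(0)\le|\mathcal F((1+\delta)Q)|=((1+\delta)^2+o(1))|\mathcal F(Q)|$. By the classical large sieve, the characters of conductor below $2\delta Q$ contribute at most $(4\delta^2Q^2+N+1)\|x\|^2$. All other characters of $\mathcal F$ have weight $1$ in $\Sigma$. Since $\delta$ is arbitrary, Theorem 2 follows. ∎

## 3. A weighted rank–trace inequality

Let $\psi\ge0$ be bounded, even and compactly supported, with $\int\psi=1$. Put $\Psi=\psi*\psi$. This function is continuous, even and nonnegative.

**Lemma 5** (after [1], [12]). *Let $\mathcal Z\subset\mathbb C$ be a finite multiset invariant under conjugation. Let $s$ be the number of its simple real points. Let $b$ be the number of its distinct multiple real points plus the number of its distinct non-real conjugate pairs. Suppose $H(\bar z)=\overline{H(z)}$ and $0\le H\le1$ on $\mathbb R$, and put*
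$$Z(u)=\sum_{z\in\mathcal Z}H(z)e^{iuz}.$$
*Then for every $L>0$,*
$$3s+4b\ge4Z(0)-\int\Psi(\alpha)|Z(L\alpha)|^2d\alpha .$$

*Proof.* In $L^2(\psi(x)dx)$ let $e_z(x)=e^{iLzx}$. Write $fg^*$ for the operator $\phi\mapsto\langle\phi,g\rangle f$. The operator
$$M=\sum_{z\in\mathcal Z}H(z)\,e_ze_{\bar z}^*$$
is Hermitian, has finite rank, and has kernel $Z(L(x-y))$. Hence
$$\operatorname{tr}M=Z(0),\qquad\operatorname{tr}M^2=\int\Psi(\alpha)|Z(L\alpha)|^2d\alpha.$$

The simple real points contribute an operator $P\ge0$ whose rank and trace are at most $s$. A multiple real point contributes a nonnegative operator of rank at most one. A conjugate pair contributes an operator of the form
$$fg^*+gf^*=\tfrac12(f+g)(f+g)^*-\tfrac12(f-g)(f-g)^*.$$
Thus $M=P+R_+-R_-$ with $R_\pm\ge0$ and $\operatorname{rank}R_+\le b$.

Decompose the span of the $e_z$ orthogonally as $V_1\oplus V_2\oplus V_3$. Here $V_1$ is the range of $R_+$, and $V_1\oplus V_2$ is the sum of the ranges of $R_+$ and $P$. Then $\dim V_1\le b$ and $\dim V_2\le s$. Let $m_i$ be the diagonal entries of $M$ in an orthonormal basis adapted to this decomposition.

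- On $V_1$, use $m_i^2\ge4m_i-4$.
- On $V_2$, use $m_i^2\ge4m_i-(2m_i+1)$. Since $R_+$ vanishes on $V_2$, these $m_i$ add up to at most $\operatorname{tr}P\le s$.
- On $V_3$, both $P$ and $R_+$ vanish. So $m_i\le0$ and $m_i^2\ge4m_i$.

Adding these gives $\operatorname{tr}M^2\ge\sum m_i^2\ge4\operatorname{tr}M-4b-3s$. ∎

## 4. Proof of Theorem 1

Write $\mathbb E$ for the average over $\chi\in\mathcal F$. Put
$$L=n\log(QT),\qquad L_\chi=n\log(qT),$$
where $q$ is the conductor of $\chi$. Then $0\le L_\chi\le L$ and $\mathbb EL_\chi=L+O(1)$.

### 4.1. Standard facts

For $\chi\in\mathcal F$, the function $L(s,\pi\otimes\chi)$ is entire and has conductor $q_\pi q^n$. For $\operatorname{Re}s>1$,
$$-\frac{L'}L(s,\pi\otimes\chi)=\sum_m\frac{\Lambda_\pi(m)\chi(m)}{m^s},$$
with $\Lambda_\pi$ supported on prime powers. The gamma factor is $\prod_{j\le n}\Gamma_{\mathbb R}(s+\mu_j)$, where the $\mu_j$ depend only on $\pi$ and $\chi(-1)$, and $\operatorname{Re}\mu_j>-1/2$.

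Write the nontrivial zeros as $\frac12+iz$. Then $|\operatorname{Im}z|\le\frac12$, and the multiset of the $z$ is invariant under conjugation. By [10, Proposition 5.7 and Theorem 5.8], there are $O(\log(Q(j+2)))$ zeros with $j\le|\operatorname{Re}z|\le j+1$, and $TL_\chi/\pi+O(T+L)$ zeros with $|\operatorname{Re}z|\le T$. Thus
$$\mathcal N=(1/\pi+o(1))\,TL\,|\mathcal F|.\tag{8}$$

We also use
$$\sum_p\sum_{k\ge2}\frac{|\Lambda_\pi(p^k)|^2}{p^k}<\infty,\qquad\sum_{p\le y}\frac{|\Lambda_\pi(p)|^2}p\sim\frac{(\log y)^2}2 .\tag{9}$$
These follow from Rankin–Selberg theory, the standard bounds on the local parameters, and Hypothesis H of Rudnick and Sarnak [14, §2]. Hypothesis H is a theorem for $n\le3$ by [14] and for $n=4$ by Kim [11].

### 4.2. Test functions

Fix $0<\lambda'<\lambda$, and note that $\lambda\le1$. Take
$$\psi(x)=\frac{\cos(\sqrt2x)}{\sqrt2\sin(\lambda'/\sqrt2)}\,\mathbf 1_{|x|\le\lambda'/2}.$$
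This is the Montgomery–Taylor choice. On the support of $\psi$, the function $\psi(x)+\int|x-y|\psi(y)dy$ is even and has second derivative $\psi''+2\psi=0$. So it is constant there, and its value at $x=\lambda'/2$ is $J(\lambda')$. Integrating it against $\psi$ gives
$$\Psi(0)+2\int_0^\infty\alpha\Psi(\alpha)\,d\alpha=J(\lambda').\tag{10}$$

Next we need an entire weight that suppresses the zeros above height $T$, including those off the line. Fix $0<\eta<1$ and a smooth even $H_0:\mathbb R\to[0,1]$ supported in $[-1+\eta,1-\eta]$. Put
$$g(y)=\frac1{2\pi}\int H_0(t)e^{-iyt}dt.$$
This is a real, even Schwartz function. Implied constants may now depend on $\pi,q_0,\theta,\lambda'$ and $H_0$.

Let $U=T^{1/3}$ and $\nu=\lceil L\rceil$. Define
$$\kappa(z)=c_\kappa\Big(\frac{\sin(z/U)}{z/U}\Big)^{2\nu},\qquad H(z)=\int_{\mathbb R}H_0(t/T)\kappa(z-t)\,dt,$$
where $c_\kappa$ is chosen so that $\int_{\mathbb R}\kappa=1$. Then $c_\kappa\ll\sqrt\nu/U$ and $\int|t|\kappa(t)dt\ll U$.

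The function $H$ is entire and even, and $0\le H\le1$ on $\mathbb R$. We have $H(z)=\int G(x)e^{izx}dx$, where
$$G(x)=T\tilde g(Tx),\qquad\tilde g(y)=g(y)\int\kappa(t)e^{-iyt/T}dt .$$
The function $G$ is real, even, of class $C^{2\nu-2}$, and supported in $|x|\le2\nu/U=o(L)$. Also $\tilde g(0)=g(0)$, $|\tilde g|\le|g|$, and
$$\tilde g(y)-g(y)\ll T^{-2/3}|y\,g(y)|\ll T^{-2/3}(1+|y|)^{-2}.\tag{11}$$

Suppose $|\operatorname{Im}z|\le\frac12$ and $\xi=|\operatorname{Re}z|>T$. In the integral defining $H(z)$ we have $|z-t|\ge\eta\xi$ and $|\sin((z-t)/U)|\le2$. So for large $T$,
$$H(z)\ll T\sqrt\nu\Big(\frac{2U}{\eta\xi}\Big)^{2\nu}\ll T\sqrt\nu\,\xi^{-\nu}.\tag{12}$$

Let $Z_\chi(u)=\sum_zH(z)e^{iuz}$, summed over all nontrivial zeros. Let $Z_\chi^T(u)$ be the same sum restricted to $|\operatorname{Re}z|\le T$. By (12), uniformly for $|u|\le L$ and $\chi\in\mathcal F$,
$$Z_\chi(u)-Z^T_\chi(u)\ll T\sqrt\nu\,e^{L/2}\sum_{j\ge\lfloor T\rfloor}j^{-\nu}\log(Qj)=o(1).\tag{13}$$

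### 4.3. The explicit formula and the first moment

Put
$$P_\chi(u)=\sum_m\frac{\Lambda_\pi(m)\chi(m)}{\sqrt m}G(\log m-u).$$
The explicit formula [14, Proposition 2.1] gives
$$Z_\chi(u)=\frac1{2\pi}\int H(t)e^{iut}\Omega_\chi(t)\,dt-P_\chi(u)-\overline{P_\chi(-u)},$$
where
$$\Omega_\chi(t)=\log(q_\pi q^n)+2\operatorname{Re}\sum_j\frac{\Gamma_{\mathbb R}'}{\Gamma_{\mathbb R}}\big(\tfrac12+\mu_j+it\big).$$
By Stirling's formula, $\Omega_\chi(t)=L_\chi+O\big(1+\big|\log\frac{2+|t|}T\big|\big)$. Using $0\le H\le1$, (12) and Plancherel's theorem, we obtain
$$Z_\chi(u)=L_\chi G(u)+E_\chi(u)-P_\chi(u)-\overline{P_\chi(-u)},\tag{14}$$
with $E_\chi(0)\ll T$ and $\int|E_\chi(u)|^2du\ll T$.

The sum $P_\chi(0)$ has length $e^{o(L)}\le Q^2$, and $G(\log m)\ll1/T$ for $m\ge2$. The large sieve and (9) give $\mathbb E|P_\chi(0)|^2\ll L^2/T^2$. Hence
$$\mathbb EZ_\chi(0)=(g(0)+o(1))TL.\tag{15}$$

### 4.4. The second moment

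For a family of functions $F=(F_\chi)$, define the seminorm
$$\|F\|_\Psi^2=\mathbb E\,\frac1L\int\Psi(u/L)|F_\chi(u)|^2du.$$

**Lemma 6.** $\|Z\|_\Psi^2\le\big(\|g\|_2^2\,J(\lambda')+o(1)\big)TL.$

*Proof.* Only $|u|\le\lambda'L$ matters. For such $u$, the sum $P_\chi(u)$ involves only $m\le e^{(\lambda'+o(1))L}$. Since $\lambda L\sim\log(Q^2T)$, there is a fixed $\varepsilon\in(0,1)$ such that all these $m$ are at most
$$X=Q^{2-2\varepsilon}T.$$

*Step 1: a crude bound.* Suppose $|f(y)|\le(1+|y|)^{-2}$. For any complex $a_m$,
$$\mathbb E\int\Big|\sum_{m\le X}a_m\chi(m)\,Tf(T(\log m-u))\Big|^2du\ll T\sum_{m\le X}|a_m|^2.\tag{16}$$
To see this, split $f$ into its restrictions to the intervals $[j,j+1)$ with $j\in\mathbb Z$. For fixed $j$ and $u$, the relevant $m$ lie in an interval of length at most $X/T\le Q^2$. The large sieve, followed by integration in $u$, bounds the mean square of the $j$-th piece by $O\big((1+|j|)^{-4}T\sum|a_m|^2\big)$. Minkowski's inequality gives (16).

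*Step 2: truncation.* Fix $C\ge1$. Let $g_C=g\mathbf 1_{[-C,C]}$ and $G_C(x)=Tg_C(Tx)$. By (11),
$$\tilde g(y)-g_C(y)\ll(C^{-1}+T^{-2/3})(1+|y|)^{-2},\tag{17}$$
with a constant independent of $C$. Define
$$P^\sharp_\chi(u)=\sum_{p\le X}\frac{\Lambda_\pi(p)\chi(p)}{\sqrt p}G_C(\log p-u),$$
$$Z^\sharp_\chi(u)=L_\chi G_C(u)-P^\sharp_\chi(u)-\overline{P^\sharp_\chi(-u)}.$$

Compare this with (14). The term $E_\chi$ has squared seminorm $O(T/L)$. By (9) and (16), so do the proper prime powers in $P_\chi$. By (9), (16) and (17), replacing $G$ by $G_C$ in the remaining terms causes an error of squared seminorm $O((C^{-1}+T^{-2/3})^2TL)$. Thus
$$\|Z-Z^\sharp\|^2_\Psi\ll(C^{-2}+o(1))TL.\tag{18}$$

*Step 3: the main terms.* Once $2C/T<\log2$, the three terms of $Z^\sharp_\chi$ have disjoint supports. Since $\Psi$ is even and continuous,
$$\|Z^\sharp\|_\Psi^2\le\big(\|g\|_2^2\,\Psi(0)+o(1)\big)TL+2\|P^\sharp\|_\Psi^2 .$$

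For each $u$, the primes in $P^\sharp_\chi(u)$ lie in an interval of length at most $2CX/T\le Q^{2-\varepsilon}$. Theorem 2 therefore gives, uniformly in $u$,
$$\mathbb E|P^\sharp_\chi(u)|^2\le(1+o(1))\sum_{p\le X}\frac{|\Lambda_\pi(p)|^2}pG_C(\log p-u)^2 .$$
Integrate in $u$ and use the uniform continuity of $\Psi$. Then apply (9) with partial summation. This gives
$$\begin{aligned}\|P^\sharp\|_\Psi^2&\le(1+o(1))\frac{T\|g\|_2^2}L\sum_{p\le X}\frac{|\Lambda_\pi(p)|^2}p\Big(\Psi\Big(\frac{\log p}L\Big)+o(1)\Big)\\&\le\Big(\|g\|_2^2\int_0^\infty\alpha\Psi(\alpha)\,d\alpha+o(1)\Big)TL .\end{aligned}$$

By (10), $\|Z^\sharp\|_\Psi^2\le(\|g\|_2^2J(\lambda')+o(1))TL$. Combine this with (18) and let $C\to\infty$. ∎

### 4.5. Counting the zeros

For each $\chi$, apply Lemma 5 to the zeros with $|\operatorname{Re}z|\le T$. Call the resulting counts $s_\chi$ and $b_\chi$. By (13), (15) and Lemma 6,
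$$\mathbb E(3s_\chi+4b_\chi)\ge\big(4g(0)-\|g\|_2^2J(\lambda')-o(1)\big)TL .$$

The left side does not depend on $H_0$ or $\lambda'$. As $H_0$ approaches $\mathbf 1_{[-1,1]}$, both $g(0)=\frac1{2\pi}\int H_0$ and $\|g\|_2^2=\frac1{2\pi}\int H_0^2$ tend to $1/\pi$. Letting also $\lambda'\to\lambda$ and using (8), we obtain
$$\liminf\frac1{\mathcal N}\sum_{\chi\in\mathcal F}(3s_\chi+4b_\chi)\ge4-J(\lambda).\tag{19}$$

Each kind of zero contributes to the various counts as follows.

| | $3s+4b$ | $\mathcal N$ | $\mathcal N_0^s$ | $\mathcal N^*$ |
|---|---|---|---|---|
| simple zero on the line | 3 | 1 | 1 | 1 |
| multiple zero on the line | 4 | $\ge2$ | 0 | 1 |
| pair of simple zeros off the line | 4 | 2 | 0 | 2 |
| pair of multiple zeros off the line | 4 | $\ge4$ | 0 | 0 |

Hence $\sum_\chi(3s_\chi+4b_\chi)$ is at most $2\mathcal N+\mathcal N_0^s$, and also at most $\mathcal N+2\mathcal N^*$. Inserting these bounds in (19) gives both assertions of Theorem 1. ∎
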